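\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
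\newcommand{\SL}{\operatorname{SL}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Bad}{\mathbf{Bad}}

\begin{document}

\title{Bounded orbits of diagonalizable flows via moving holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a Lie group $G$, a lattice $\Gamma$ in $G$ and an $\Ad$-diagonalizable one-parameter subgroup $F$ of $G$, let
\[
E(F)=\{x\in G/\Gamma: Fx\textrm{ is bounded}\}.
\]
We show that $E(F)$ is hyperplane absolute winning, which proves a conjecture of An, Guan and Kleinbock. For forward orbits the same property holds along every expanding horospherical orbit. When $\Gamma$ is an irreducible lattice in a semisimple group, the flow can be replaced by an arbitrary sequence in $G$ with lacunary norms. The proof finds bounded orbits inside the survivor set of a full shift with moving holes.

As an application we show that for all $m,n$ and all positive weights, the set of weighted badly approximable $m\times n$ matrices is hyperplane absolute winning. This answers a question of Kleinbock, and gives the analogue of Schmidt's conjecture for systems of linear forms.
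\end{abstract}

\maketitle

\section{Introduction}

The link between bounded orbits on homogeneous spaces and badly approximable numbers was developed by Dani \cite{Dani-85,Dani-86}. Let $G$ be a Lie group with Lie algebra $\fg$, let $\Gamma$ be a lattice in $G$, and let $F=\{g_t:t\in\R\}$ be a one-parameter subgroup. A subset of $G/\Gamma$ is called \emph{bounded} if its closure is compact. The set
\[
E(F):=\{x\in G/\Gamma: Fx\textrm{ is bounded}\}
\]
may be viewed as the survivor set of an open dynamical system whose hole lies at infinity. It is a null set if $G/\Gamma$ is noncompact and the flow is ergodic. Suppose that $F$ is \emph{$\Ad$-diagonalizable}, by which we mean that every $\Ad g_t$ is diagonalizable over $\C$. Then $E(F)$ has full Hausdorff dimension by the work of Dani \cite{Dani-86} in real rank one and of Kleinbock and Margulis \cite{KM-96} in general.

Full dimension gives no information on the intersection $E(F)\cap E(F')$ for two flows. Kleinbock and Weiss \cite{KW-13} proved a winning property for a modified Schmidt game, but their game depends on the flow. An, Guan and Kleinbock \cite{AGK} conjectured that $E(F)$ is always \emph{hyperplane absolute winning}, a property which does not refer to $F$, and they proved this for $\SL_3(\R)/\SL_3(\Z)$. The conjecture was then verified for certain flows on $\SL_n(\R)/\SL_n(\Z)$ by Guan and Wu \cite{Guan-Wu}, and for products of copies of $\SL_2(\R)$ by An, Ghosh, Guan and Ly \cite{AGGL}.

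All results on this conjecture that we know of restrict either the group or the flow. In this paper we prove it in general. Our approach is to replace the one hole at infinity by a larger system of moving holes, and to count survivors in the manner of Kong, Sun and Wang \cite{KSW}.

\subsection{Bounded orbits on homogeneous spaces}
We recall the game introduced in \cite{BFKRW}. Fix $\beta\in(0,1/3)$. Bob starts with a closed ball $B_0\subset\R^d$. When he has played a ball $B_i$ of radius $\rho_i$, Alice deletes the $\rho$-neighbourhood of an affine hyperplane for some $\rho\le\beta\rho_i$. Bob then plays a ball $B_{i+1}$ of radius at least $\beta\rho_i$ in what is left of $B_i$. A set $S\subset\R^d$ is \emph{hyperplane absolute winning} (HAW) if for every $\beta$ Alice can ensure that $\bigcap_iB_i$ meets $S$.

HAW sets are winning for Schmidt's game, and hence have full Hausdorff dimension in every nonempty open set. The class of HAW sets is closed under countable intersections and under $C^1$ diffeomorphisms (cf.~\cite{BFKRW}). A subset $S$ of an open set $\Omega\subset\R^d$ is \emph{HAW on $\Omega$} if $S\cup(\R^d\setminus\Omega)$ is HAW. A subset of a manifold is HAW if this holds in each chart of some atlas (cf.~\cite{AGK}).

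Write $F^+:=\{g_t:t\ge0\}$. The \emph{expanding horospherical subgroup} $H^+$ is the connected subgroup of $G$ whose complexified Lie algebra is the sum of the eigenspaces of $\Ad g_1$ with eigenvalues of modulus larger than $1$.

\begin{theorem}\label{thm:flow}
Let $\Gamma$ be a lattice in a Lie group $G$, and let $F$ be an $\Ad$-diagonalizable one-parameter subgroup of $G$.
\begin{enumerate}[{\rm(i)}]
\item The set $E(F)$ is HAW on $G/\Gamma$.
\item If $H^+$ is nontrivial, then for every $x\in G/\Gamma$ the set $\{h\in H^+: F^+hx\textrm{ is bounded}\}$ is HAW on $H^+$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) is the conjecture of \cite[Section 7]{AGK}. It implies that for any countable family $\{F_i\}$ of $\Ad$-diagonalizable one-parameter subgroups, commuting or not, the set $\bigcap_iE(F_i)$ has full Hausdorff dimension.
\end{remark}

The group law of $F$ plays almost no role in the proof. Fix a norm on $\fg$, and let $\|g\|$ be the operator norm of $\Ad g$. We call a countable family $(g_n)$ in $G$ \emph{lacunary} if
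\begin{equation}\label{eq:lacunary}
\sup_{R>0}\#\{n: R\le\|g_n\|<2R\}<\infty.
\end{equation}

\begin{theorem}\label{thm:sequence}
Let $G$ be a connected semisimple Lie group with finite centre and without compact factors, and let $\Gamma$ be an irreducible lattice in $G$. For any lacunary family $(g_n)$ in $G$, the set of $x\in G/\Gamma$ for which $\{g_nx\}_n$ is bounded is HAW on $G/\Gamma$.
\end{theorem}

\begin{example}
Let $G=\SL_l(\R)$ with $l\ge2$. For each $n\in\N$ choose any traceless diagonal matrix $D_n$ whose largest and smallest entries differ by $1$, and any $k_n\in\operatorname{SO}(l)$. Then $g_n=\exp(nD_n)k_n$ defines a lacunary family. So the direction of the trajectory may change arbitrarily at each step.
\end{example}

\subsection{Weighted badly approximable matrices}
Let $\mathbf r=(r_1,\ldots,r_m)$ and $\mathbf s=(s_1,\ldots,s_n)$ be \emph{weights}, that is, vectors with positive entries and $\sum_ir_i=\sum_js_j=1$. Let $\Bad(\mathbf r,\mathbf s)$ be the set of real $m\times n$ matrices $Y$ such that
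\[
\inf_{\mathbf p\in\Z^m,\ \mathbf q\in\Z^n\setminus\{0\}}\ \max_{1\le i\le m}|(Y\mathbf q+\mathbf p)_i|^{1/r_i}\cdot\max_{1\le j\le n}|q_j|^{1/s_j}>0.
\]
For equal weights this set is winning by Schmidt \cite{Schmidt}, and HAW by Broderick, Fishman and Simmons \cite{BFS}. Kleinbock \cite{Kleinbock} asked whether it is winning for general weights. Its full dimension is known (cf.~\cite{KW-10}).

Most of the later progress concerns vectors. For $(m,n)=(2,1)$ Schmidt conjectured that the sets for two different weights intersect, and this was proved by Badziahin, Pollington and Velani \cite{BPV}. In the same case An \cite{An} obtained the winning property, and Nesharim and Simmons \cite{NS} the HAW property. For $n=1$ and arbitrary $m$, intersections were studied by Beresnevich \cite{Beresnevich}, and the HAW property was proved by Beresnevich, Nesharim and Yang \cite{BNY}. Our next result covers all matrices.

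\begin{theorem}\label{thm:matrices}
For all $m,n\in\N$ and all weights $\mathbf r,\mathbf s$, the set $\Bad(\mathbf r,\mathbf s)$ is HAW in $\R^{m\times n}$. In particular, for any sequence of weights $(\mathbf r_k,\mathbf s_k)$ we have
\[
\dim_H\bigcap_{k=1}^\infty\Bad(\mathbf r_k,\mathbf s_k)=mn.
\]
\end{theorem}

\subsection{Moving holes}
Consider the full shift on $b$ symbols, and forbid one word of length $m$ at each position, the word being allowed to depend on the position. Kong, Sun and Wang \cite[Lemma 3.2]{KSW} showed that the sets $\Sigma_k$ of surviving words satisfy
\begin{equation}\label{eq:KSW}
|\Sigma_{k+m}|\ge b|\Sigma_{k+m-1}|-|\Sigma_k|.
\end{equation}
Each lost word is charged to a surviving prefix, so the bound does not depend on where the holes are. We may therefore add whatever holes we find useful, as long as each of them is small relative to some surviving prefix.

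In our problem words are balls in a chart, and the obvious holes are the balls that $g_n$ sends high into a cusp. Such a hole need not be small relative to a nearby ancestor. Indeed, $g_n$ stretches a small ball mainly in its most expanded directions, and a rational subspace which is almost invariant under these directions can keep the whole image in the cusp. So for every time $n$, and at every earlier scale, we also delete the balls along which some rational subspace of $\fg$ grows too slowly. The main point is that this enlarged system needs no further holes. By Lemma \ref{lem:key}, an almost invariant rational subspace produces a short vector in a suitable deformation of the lattice. Such short vectors are rare inside any ball that survived the same test at a coarser scale.

Several ingredients come from earlier work. Recursions like \eqref{eq:KSW} with unbounded depth underlie the generalised Cantor sets of Badziahin and Velani \cite{BV}; see also Peres and Schlag \cite{PS}. From \cite{BNY} we take the reduction of the HAW property to fractal measures, and the plan of combining quantitative nondivergence with auxiliary conditions imposed in advance. The auxiliary conditions there come from a second diagonal flow. Ours are modelled on the avoidance principle for unipotent orbits, in the effective form of Lindenstrauss, Margulis, Mohammadi and Shah \cite{LMMS}, although we do not use their theorem.

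The paper is arranged in the following way. In Section \ref{sec:holes} we extend \eqref{eq:KSW} and transfer it to fractal measures. In Section \ref{sec:short} we relate almost invariant vectors to short vectors. These results are combined in Section \ref{sec:winning} into a general criterion for the HAW property. Theorems \ref{thm:flow} and \ref{thm:sequence} are proved in Section \ref{sec:flows}, and Theorem \ref{thm:matrices} in Section \ref{sec:application}. Section \ref{sec:final} contains some comments on the hypotheses.

\section{Survivor sets with moving holes of unbounded depth}\label{sec:holes}

In this section we give a condition under which a survivor set is nonempty, and explain how it will be used to prove the HAW property.

Let $M\in\N$ and $\cD=\{0,1,\ldots,M-1\}$. Suppose that for each $k\in\N$ we are given a set $\om^k\subset\cD^k$, whose elements are called \emph{holes}. Let $\Sigma_k$ be the set of words $\bd\in\cD^k$ such that no prefix of $\bd$, including $\bd$ itself, is a hole. The set $\Sigma_0$ consists of the empty word. We say that a family of holes in $\om^k$ has \emph{depth} $j\in\{1,\ldots,k\}$ and \emph{weight} $\theta$ if every word of $\Sigma_{k-j}$ is a prefix of at most $\theta(M/2)^j$ members of the family.

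\begin{lemma}\label{lem:counting}
Suppose that each $\om^k$ is a countable union of families with depths $j_i$ and weights $\theta_i$, where $\sum_i\theta_i\le1$. Then $|\Sigma_k|\ge\frac M2|\Sigma_{k-1}|$ for all $k\in\N$. In particular, there is an infinite word none of whose prefixes is a hole.
\end{lemma}

\begin{proof}
A word of $\Sigma_{k-1}\times\cD$ which is not in $\Sigma_k$ belongs to one of the families, say the $i$-th, and its prefix of length $k-j_i$ lies in $\Sigma_{k-j_i}$. Thus
\[
|\Sigma_k|\ge M|\Sigma_{k-1}|-\sum_i\theta_i(M/2)^{j_i}|\Sigma_{k-j_i}|.
\]
If the lemma holds at all levels below $k$, then $(M/2)^{j-1}|\Sigma_{k-j}|\le|\Sigma_{k-1}|$ for $1\le j\le k$. So the sum is at most $\frac M2|\Sigma_{k-1}|$, which completes the induction. The last assertion follows by compactness.
\end{proof}

From now on all balls are closed, and $tB$ denotes the ball with the same centre as $B$ and $t$ times its radius. A nonzero Borel measure $\mu$ on $\R^d$ is \emph{Ahlfors regular} if there are $s>0$, $r_\mu>0$ and $C_\mu\ge1$ such that
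\[
C_\mu^{-1}r^s\le\mu(B(y,r))\le C_\mu r^s\quad\forall y\in\supp\mu,\ 0<r\le r_\mu.
\]
It is \emph{absolutely decaying} if there are $C,\tau>0$ such that, for all these balls and all $\ep>0$, the $\ep r$-neighbourhood of any affine hyperplane meets $B(y,r)$ in a set of measure at most $C\ep^\tau\mu(B(y,r))$. The following criterion is due to Beresnevich, Nesharim and Yang.

\begin{proposition}[\cite{BNY}]\label{prop:BNY}
If a Borel set $S\subset\R^d$ meets the support of every Ahlfors regular absolutely decaying measure on $\R^d$, then $S$ is HAW.
\end{proposition}

The next lemma codes a part of $\supp\mu$ by words. It is important that the constant $C_1$ does not depend on $b$.

\begin{lemma}\label{lem:tree}
Let $\mu$ be Ahlfors regular, and put $C_1:=2\cdot4^sC_\mu^2$. Let $y_0\in\supp\mu$, $0<r_0\le r_\mu/2$ and $b\ge2$. Then there are $M\in\N$ and balls $B_\bd$, $\bd\in\bigcup_{k\ge0}\cD^k$, with the following properties.
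\begin{enumerate}[{\rm(i)}]
\item $B_\emptyset=B(y_0,r_0)$. For $\bd\in\cD^k$ the ball $B_\bd$ is centred in $\supp\mu$ and has radius $r_0b^{-k}$. If $\bc$ is a prefix of $\bd$, then $B_\bd\subset B_\bc$.
\item Let $\bc\in\cD^k$, and let $E$ be a Borel set with $\mu(E\cap2B_\bc)\le\eta\,\mu(2B_\bc)$. Then for $j\in\N$ the word $\bc$ is a prefix of at most $\eta C_1^{j+1}(M/2)^j$ words $\bd\in\cD^{k+j}$ with $B_\bd\subset E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M:=\lceil C_\mu^{-2}(b/4)^s\rceil$, so that $b^s\le C_1M/2$. Suppose $B_\bc=B(y,r)$ has been defined. Take a maximal subset of $B(y,r/2)\cap\supp\mu$ whose points are at mutual distances larger than $2r/b$. The balls of radius $2r/b$ around these points cover $B(y,r/2)\cap\supp\mu$, so there are at least $M$ points. The balls of radius $r/b$ around $M$ of them are pairwise disjoint and lie in $B_\bc$. We take them as the children of $B_\bc$. This gives (i).

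The balls counted in (ii) are pairwise disjoint subsets of $E\cap2B_\bc$. Comparing measures, we see that their number is at most $2^sC_\mu^2\eta\,b^{js}\le\eta C_1^{j+1}(M/2)^j$.
\end{proof}

\section{Short vectors and almost invariant vectors}\label{sec:short}

Throughout this section and the next, $G$ is a connected semisimple Lie group with trivial centre and without compact factors, and $\Gamma$ is an irreducible lattice which is not cocompact. We identify $G$ with $\Ad G$. Replacing $\Gamma$ by a commensurable lattice does not change which subsets of $G$ have bounded image in $G/\Gamma$. So by Margulis' arithmeticity theorem (cf.~\cite{Margulis} and \cite[Chapter 5]{Morris}) we may assume that we are in one of the two cases below. In each case we define a group $\widehat G\supset G$, a Euclidean space $V$ on which $\widehat G$ acts linearly, a set $\cW\subset V$, and a function $\delta$ on $\widehat G$.

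\medskip
\textbf{Case A (arithmetic lattices).} There is a lattice $\fg_\Z\subset\fg$ with $[\fg_\Z,\fg_\Z]\subset\fg_\Z$, the Lie algebra $\fg_\Z\otimes\Q$ is simple, and $\Gamma$ is the stabilizer of $\fg_\Z$ in $G$. Put $N:=\dim\fg$, and declare a basis of $\fg_\Z$ to be orthonormal. Let
\[
\widehat G:=\SL(\fg),\qquad V:=\bigoplus_{k=1}^{N-1}\textstyle\bigwedge^k\fg,\qquad \delta(g):=\min\{\|gv\|:v\in\fg_\Z\setminus\{0\}\}.
\]
Let $\cW$ be the set of nonzero vectors $v_1\wedge\cdots\wedge v_k$ with $v_i\in\fg_\Z$ and $1\le k<N$. If such a vector were fixed by $G$, then $v_1,\ldots,v_k$ would span a proper rational ideal. Hence
\begin{equation}\label{eq:not-fixed}
\textrm{no vector in }\cW\textrm{ is fixed by }G.
\end{equation}

\textbf{Case B (real rank one).} Fix an Iwasawa decomposition $G=K\exp(\fa)\exp(\fn)$, and an inner product on $\fg$ for which $K$ acts orthogonally and $\fa$ symmetrically. Let $v_0$ be a unit vector in $\bigwedge^{\dim\fn}\fn$, and let $V\subset\bigwedge^{\dim\fn}\fg$ be the span of $Gv_0=\R_{>0}Kv_0$. The open horoballs in the symmetric space $K\backslash G$ are the sets $\{Kg:\|gw\|<1\}$ with $w\in Gv_0$, and a horoball determines $w$ up to sign. By Garland and Raghunathan \cite{GR} there is a $\Gamma$-invariant family of pairwise disjoint open horoballs whose complement is compact modulo $\Gamma$. Let $\cW$ be the set of the corresponding vectors $w$, and put
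\[
\widehat G:=G,\qquad\delta(g):=\inf_{w\in\cW}\|gw\|.
\]
Since the horoballs are disjoint, for every $g\in G$
\begin{equation}\label{eq:unique}
\textrm{at most one }w\in\cW\textrm{, up to sign, satisfies }\|gw\|<1.
\end{equation}

In both cases, for every $\ep>0$
\begin{equation}\label{eq:Mahler}
\{g\Gamma: g\in G,\ \delta(g)\ge\ep\}\textrm{ is bounded in }G/\Gamma.
\end{equation}
In Case A this is Mahler's criterion, together with the properness of the map $g\Gamma\mapsto g\fg_\Z$ (cf.~\cite[Theorem 1.13]{Raghunathan}). In Case B it holds because the points $Kg$ with $\delta(g)\ge\ep$ lie within a bounded distance of the complement of the horoballs.

Let $\Omega\subset\R^d$ be open, and let $\phi:\Omega\to G$ be real analytic. For $g\in\widehat G$ and a ball $B\subset\Omega$ define
\[
\Delta(g,B):=\inf_{w\in\cW}\ \max_{y\in B}\|g\phi(y)w\|.
\]
The following is a form of the quantitative nondivergence theorem of Kleinbock and Margulis \cite{KM-98}. Note that its constants are uniform in $g$.

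\begin{lemma}\label{lem:QND}
Let $\mu$ be Ahlfors regular and absolutely decaying, and let $y_0\in\Omega\cap\supp\mu$. There are a neighbourhood $\Omega_0\subset\Omega$ of $y_0$ and constants $C_2,\alpha>0$ with the following property. If $B\subset\Omega_0$ is a ball centred in $\supp\mu$, $g\in\widehat G$ and $\Delta(g,B)\ge1$, then
\[
\mu\big(\{y\in B:\delta(g\phi(y))<\ep\}\big)\le C_2\ep^\alpha\mu(B)\quad\forall\ep>0.
\]
\end{lemma}

\begin{proof}
We use two results of Kleinbock, Lindenstrauss and Weiss \cite{KLW}. All balls in this proof are centred in $\supp\mu$. The first result \cite[Proposition 7.3]{KLW} says the following. Suppose that $\mu$ is doubling and absolutely decaying, and that the partial derivatives at $y_0$ of all positive orders of a smooth map $(f_1,\ldots,f_l)$ span $\R^l$. Then there are a neighbourhood $\Omega_1$ of $y_0$ and $C,\alpha>0$ such that
\begin{equation}\label{eq:good}
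\mu\big(\{y\in B':|f(y)|<\ep\}\big)\le C\Big(\frac{\ep}{\max_{B'}|f|}\Big)^{\alpha}\mu(B')
\end{equation}
for all balls $B'\subset\Omega_1$, all $\ep>0$ and all nonzero $f$ in the span of $1,f_1,\ldots,f_l$.

We choose $1,f_1,\ldots,f_l$ to be a basis of the space of functions near $y_0$ spanned by $1$ and the matrix entries of $\phi$ on $V$. The condition on derivatives holds by analyticity. Every coordinate of $g\phi(y)w$ lies in this space. So, after enlarging $C$, \eqref{eq:good} also holds for all the functions $f(y)=\|g\phi(y)w\|$ with $g\in\widehat G$ and $w\in\cW$. In particular, there is $\rho\in(0,1]$ such that these functions satisfy
\[
\max_{B'\cap\supp\mu}f\ge\rho\max_{B'}f.
\]
Take $\Omega_0$ so small that $3^{\dim\fg}B\subset\Omega_1$ for all balls $B\subset\Omega_0$.

In Case A we apply the second result \cite[Theorem 4.3]{KLW}. It concerns a continuous map $\psi:3^NB\to\SL_N(\R)$ and a measure $\mu$ which is doubling on $3^NB$. Suppose that for each nonzero decomposable $w\in\bigwedge^k\Z^N$, $1\le k\le N$, the function $f=\|\psi(\cdot)w\|$ satisfies \eqref{eq:good} for all balls $B'\subset3^NB$, and $\max_{B\cap\supp\mu}f\ge\rho$. Then for $\ep\le\rho$ the set of $y\in B$ for which $\psi(y)\Z^N$ has a nonzero vector shorter than $\ep$ has measure at most $C'(\ep/\rho)^\alpha\mu(B)$. Here $C'$ depends only on $d,N,C,\alpha$ and the doubling constant. For $\psi=g\phi$ the hypotheses follow from $\Delta(g,B)\ge1$, the case $k=N$ being trivial. This proves the lemma in Case A.

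In Case B we may assume $\ep<1$. Let $E$ be the set to be estimated. For $y\in E\cap\supp\mu$ choose $w_y\in\cW$ with $\|g\phi(y)w_y\|<\ep$. Let $B_y$ be the largest ball centred at $y$ in whose interior $\|g\phi(\cdot)w_y\|<1$. Since $\Delta(g,B)\ge1$, we have $B_y\subset3B$, and the maximum of $\|g\phi(\cdot)w_y\|$ on $B_y$ is $1$. By \eqref{eq:unique} and continuity, $\|g\phi(\cdot)w\|\ge1$ on $B_y$ for all $w\in\cW\setminus\{\pm w_y\}$. So \eqref{eq:good} gives $\mu(E\cap B_y)\le C\ep^\alpha\mu(B_y)$. By the Besicovitch covering theorem, $\mu(E)$ is at most a constant times $\ep^\alpha\mu(3B)$. The lemma follows because $\mu$ is doubling.
\end{proof}

For $Z\in\fg$ and $v\in V$ write $Z\cdot v:=\frac{d}{dt}\big|_{t=0}\exp(tZ)v$. The next lemma turns an almost invariant vector of moderate length into a short vector. The element $h$ in it depends on neither $g$ nor $w$.

\begin{lemma}\label{lem:key}
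There are $L\in\N$, $L\ge2$, and $T_*>1$ such that the following holds. For every nilpotent $Z\in\fg$ with $\|Z\|=1$ and every $T\ge T_*$ there is $h=h(Z,T)\in\widehat G$ such that
\begin{enumerate}[{\rm(i)}]
\item $\|hv\|\ge T^{-L}\|v\|$ for all $v\in V$;
\item if $g\in G$ and $w\in\cW$ satisfy $\|gw\|\le T$ and $\|Z\cdot gw\|\le T^{-L}$, then
\[
\min\{\delta(g),\delta(hg)\}<T^{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The constants $C$ below depend only on $G$, $\Gamma$ and the choices made above. In (ii) we may assume that $\delta(g)\ge T^{-1}$.

\textbf{Case A.} Put $L:=N(N+3)$. Let $\mathsf B$ be the Killing form, and let
\[
\Pi:=\{v\in\fg:\mathsf B(v,Z)=0\}.
\]
Let $h\in\SL(\fg)$ multiply the hyperplane $\Pi$ by $T^{-(N+2)}$, and its Euclidean normal line by $T^{(N+2)(N-1)}$. The smallest singular value of $h$ on $\bigwedge^k\fg$ is $T^{-(N+2)k}$ for $k<N$. This gives (i).

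Let $g,w$ be as in (ii), with $w\in\bigwedge^k\fg_\Z$. The lattice $\Lambda:=g\fg_\Z$ is closed under the bracket, and it has no nonzero vector shorter than $T^{-1}$. By Mahler's transference theorem (cf.~\cite[Chapter VIII]{Cassels}) there are $N$ linearly independent linear forms on $\fg$ of norm at most $CT$ which take integer values on $\Lambda$. Their $k$-fold exterior products span the dual of $\bigwedge^k\fg$. By \eqref{eq:not-fixed} the map $X\mapsto X\cdot gw$ is not identically zero. So for one of these products, say $\zeta$, the linear form
\[
\lambda(X):=\zeta(X\cdot gw),\qquad X\in\fg,
\]
is nonzero. If $X\in\Lambda$, then $X\cdot gw\in\bigwedge^k\Lambda$, and hence $\lambda(X)\in\Z$. Since $\|\zeta\|\le CT^{N-1}$, we also have
\[
\|\lambda\|\le CT^N\quad\textrm{and}\quad|\lambda(Z)|\le CT^{N-1-L}.
\]

The form $\mathsf B$ is nondegenerate, $G$-invariant, and integral on $\fg_\Z$. So there is $p\in\N$, depending only on $\fg_\Z$, such that $p\lambda=\mathsf B(v,\cdot)$ for some $v\in\Lambda\setminus\{0\}$. This vector satisfies $\|v\|\le CT^N$ and $\dist(v,\Pi)\le CT^{N-1-L}$. Therefore,
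\[
\delta(hg)\le\|hv\|\le CT^{N-(N+2)}+CT^{N-1-L+(N+2)(N-1)}\le 2CT^{-2}.
\]
This is less than $T^{-1}$ if $T_*$ is large.

\textbf{Case B.} A nontrivial element of $\exp(\fn)$ fixes exactly one boundary point of the symmetric space. So if $Z'\in\fn\setminus\{0\}$, $u\in Kv_0$ and $Z'\cdot u=0$, then $u=\pm v_0$. We apply the \L ojasiewicz inequality (cf.~\cite[Theorem 6.4]{BM}) on the product of the unit sphere of $\fn$ with $Kv_0$, which is a compact analytic manifold. It gives $p\in\N$ such that
\begin{equation}\label{eq:Loj}
\dist(u,\R v_0)\le C\|Z'\cdot u\|^{1/p}\quad\textrm{for all }u\in Kv_0\textrm{ and all unit }Z'\in\fn.
\end{equation}
Put $L:=6p+1$. Since $Z$ is nilpotent, we can write $Z=\Ad(k)Z'$ with $k\in K$ and $Z'\in\fn$. Choose $a\in\exp(\fa)$ with $av_0=T^{-3}v_0$, and let $h:=ak^{-1}$. All eigenvalues of $a$ on $V$ lie in $[T^{-3},T^3]$, which gives (i).

Let $g,w$ be as in (ii), and put $v:=k^{-1}gw$. Then $T^{-1}\le\|v\|\le T$ and $\|Z'\cdot v\|\le T^{-L}$. By \eqref{eq:Loj} applied to $v/\|v\|$ we get $\dist(v,\R v_0)\le CT^{1+(1-L)/p}=CT^{-5}$. Hence
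\[
\delta(hg)\le\|av\|\le T^{-3}\cdot T+T^3\cdot CT^{-5}=(1+C)T^{-2},
\]
which is again less than $T^{-1}$ if $T_*$ is large.
\end{proof}

\section{Winning property of bounded trajectories}\label{sec:winning}

In this section we construct the moving holes, and prove the criterion from which all our theorems follow. We keep the notation of Section \ref{sec:short}.

\begin{proposition}\label{prop:main}
Let $H$ be a closed connected subgroup of $G$ with Lie algebra $\fh$, let $g_*\in G$, and let $\phi:\Omega\to Hg_*$ be an analytic submersion defined on an open set $\Omega\subset\R^d$. Let $(g_n)$ be a lacunary family in $G$. Suppose that there are $c_0>0$ and $\sigma\in(0,1]$ such that
\begin{enumerate}[{\rm(a)}]
\item for each $n$ there is a nilpotent $X_n\in\fh$ with $\|X_n\|=1$ and $\|\Ad(g_n)X_n\|\ge c_0\|g_n\|$;
\item for each ball $B\subset\Omega$ we have $\Delta(g_n,B)\ge\|g_n\|^\sigma$ for all but finitely many $n$.
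\end{enumerate}
Then the set $S:=\{y\in\Omega:\{g_n\phi(y)\Gamma\}_n\textrm{ is bounded}\}$ is HAW on $\Omega$.
\end{proposition}

\begin{proof}
The set $S$ is Borel. Let $\mu$ be an Ahlfors regular absolutely decaying measure with $\supp\mu\subset\Omega$. By Proposition \ref{prop:BNY} it is enough to find a point in $S\cap\supp\mu$. We do this in five steps.

\smallskip
\textbf{Step 1. Choice of constants.} Fix $y_0\in\supp\mu$. Let $C_1$ be as in Lemma \ref{lem:tree}, let $\Omega_0,C_2,\alpha$ be as in Lemma \ref{lem:QND}, and let $L,T_*$ be as in Lemma \ref{lem:key}. Choose $r_0\le r_\mu/2$ so small that $B(y_0,2r_0)\subset\Omega_0$ and that, for some $C_3\ge1$, the following holds for all $y,y'\in B(y_0,r_0)$ and $0<r\le r_0$:
\begin{gather}
\phi(y)=\exp(X)\phi(y')\quad\textrm{for some }X\in\fg\textrm{ with }\|X\|\le C_3|y-y'|,\label{eq:Lipschitz}\\
\exp(X)\phi(y)\in\phi(B(y,r))\quad\textrm{for all }X\in\fh\textrm{ with }\|X\|\le r/C_3.\label{eq:open}
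\end{gather}
This is possible because $\phi$ is a submersion. By the equivalence of norms on a finite-dimensional space there is $C_4>0$ such that every polynomial $P:\R\to V$ of degree at most $\dim V$ satisfies
\begin{equation}\label{eq:Markov}
\|P'(0)\|\le\frac{C_4}{R}\max\{\|P(t)\|:|t|\le c_0r_0R/C_3\}\quad\forall R>0.
\end{equation}

Put $\kappa:=\sigma/(L+2)$, and fix $b\ge2$ such that
\begin{equation}\label{eq:b}
b^{\alpha\kappa}\ge2C_1^L.
\end{equation}
Let $M$ and the balls $B_\bd$ be given by Lemma \ref{lem:tree}. Note that $2B_\bd\subset\Omega_0$ for all $\bd$. Define integers $\ell_n\ge0$ and numbers $T_q$ by
\[
b^{\ell_n}\le\|g_n\|<b^{\ell_n+1},\qquad T_q:=b^{\kappa q}.
\]
By \eqref{eq:lacunary} there is $J\in\N$ such that each integer equals $\ell_n$ for at most $J$ indices $n$. Since $\kappa(L+1)<1$ and (b) holds, we can choose $q_0\in\N$ so large that
\begin{gather}
T_q\ge T_*\quad\textrm{and}\quad C_4T_qb^{-q}\le T_q^{-L}\quad\forall q\ge q_0,\label{eq:q-1}\\
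\Delta(g_n,2B_\emptyset)\ge b^{\sigma\ell_n}\quad\textrm{whenever }\ell_n\ge q_0,\label{eq:q-2}\\
2JC_1C_2\sum_{q\ge q_0}2^{-q}\le\frac12.\label{eq:q-3}
\end{gather}
Finally, choose $\ep>0$ such that
\begin{equation}\label{eq:ep}
JC_2\,\ep^\alpha C_1^{q_0+1}\le\frac12.
\end{equation}

\textbf{Step 2. The holes.} For each $n$ with $\ell_n\ge q_0$ we introduce the family of \emph{cusp holes}
\[
\om(n):=\big\{\bd\in\cD^{\ell_n}:\delta(g_n\phi(y))<\ep\ \ \forall y\in B_\bd\big\},
\]
and for each integer $q$ with $q_0\le q<\ell_n$ the family of \emph{tube holes}
\[
\om(n,q):=\big\{\bd\in\cD^{\ell_n-q}:\Delta(g_n,2B_\bd)<T_q\big\}.
\]
There are no other holes. Let $\Sigma_k$ be the corresponding sets of survivors. Then
\begin{equation}\label{eq:survivor}
\Delta(g_n,2B_\bc)\ge T_q\quad\textrm{whenever }q_0\le q\le\ell_n\textrm{ and }\bc\in\Sigma_{\ell_n-q}.
\end{equation}
For $q<\ell_n$ this is the definition of a survivor, and for $q=\ell_n$ it follows from \eqref{eq:q-2}.

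\smallskip
\textbf{Step 3. The weight of the cusp holes.} Let $\bc\in\Sigma_{\ell_n-q_0}$. By \eqref{eq:survivor} we have $\Delta(g_n,2B_\bc)\ge1$. So Lemma \ref{lem:QND} shows that the set where $\delta(g_n\phi(y))<\ep$ has relative measure at most $C_2\ep^\alpha$ in $2B_\bc$. By Lemma \ref{lem:tree} (ii),
\begin{equation}\label{eq:weight-cusp}
\om(n)\textrm{ has depth }q_0\textrm{ and weight }C_2\,\ep^\alpha C_1^{q_0+1}.
\end{equation}

\textbf{Step 4. The weight of the tube holes.} Fix $n$ and $q$ with $q_0\le q<\ell_n$. Put
\[
Z:=\frac{\Ad(g_n)X_n}{\|\Ad(g_n)X_n\|},\qquad h:=h(Z,T_q),
\]
where $h$ is given by Lemma \ref{lem:key}, and let
\[
E:=\big\{y\in\Omega:\min\{\delta(g_n\phi(y)),\ \delta(hg_n\phi(y))\}<T_q^{-1}\big\}.
\]

We claim that $B_\bd\subset E$ for every $\bd\in\om(n,q)$. Indeed, there is $w\in\cW$ such that $\|g_n\phi(\cdot)w\|<T_q$ on $2B_\bd$. Take $y\in B_\bd$ and put $v:=g_n\phi(y)w$. The radius of $B_\bd$ is $r=r_0b^{q-\ell_n}$. So by \eqref{eq:open},
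\[
\big\|\exp\big(t\Ad(g_n)X_n\big)v\big\|=\|g_n\exp(tX_n)\phi(y)w\|<T_q\quad\textrm{for }|t|\le r/C_3.
\]
By (a) we have $\|\Ad(g_n)X_n\|\ge c_0b^{\ell_n}$. It follows that $\|\exp(tZ)v\|<T_q$ for $|t|\le c_0r_0b^q/C_3$. Since $Z$ is nilpotent, $\exp(tZ)v$ is a polynomial in $t$ of degree at most $\dim V$. Thus \eqref{eq:Markov} and \eqref{eq:q-1} give
\[
\|Z\cdot v\|\le C_4T_qb^{-q}\le T_q^{-L}.
\]
As $\|v\|<T_q$, Lemma \ref{lem:key} (ii) yields $y\in E$. This proves the claim.

Next, let $q':=\min\{Lq,\ell_n\}$ and $j:=q'-q$. Then $1\le j\le Lq$ and $j\le\ell_n-q$. For every $\bc\in\Sigma_{\ell_n-q'}$ we have
\[
\Delta(g_n,2B_\bc)\ge T_q^L.
\]
If $q'=Lq$, this is \eqref{eq:survivor}. If $q'=\ell_n$, it follows from \eqref{eq:q-2}, because $\sigma\ell_n\ge\kappa Lq$. By Lemma \ref{lem:key} (i) we also get $\Delta(hg_n,2B_\bc)\ge1$. Applying Lemma \ref{lem:QND} to both $g_n$ and $hg_n$, we obtain
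\[
\mu(E\cap2B_\bc)\le2C_2T_q^{-\alpha}\mu(2B_\bc).
\]
By \eqref{eq:b} we have $T_q^{-\alpha}C_1^{j}\le(C_1^Lb^{-\alpha\kappa})^q\le2^{-q}$. So the claim and Lemma \ref{lem:tree} (ii) show that
\begin{equation}\label{eq:weight-tube}
\om(n,q)\textrm{ has depth }j\textrm{ and weight }2C_1C_2\,2^{-q}.
\end{equation}

\textbf{Step 5. Conclusion.} The holes of a given length $k$ come from at most $J$ families $\om(n)$, namely those with $\ell_n=k$, and for each $q\ge q_0$ from at most $J$ families $\om(n,q)$, namely those with $\ell_n=k+q$. By \eqref{eq:weight-cusp}, \eqref{eq:weight-tube}, \eqref{eq:q-3} and \eqref{eq:ep}, their total weight is at most $1$. So Lemma \ref{lem:counting} gives an infinite word none of whose prefixes is a hole. The balls of its prefixes shrink to a point $y\in\supp\mu$.

Let $\ell_n\ge q_0$. The prefix of length $\ell_n$ is not in $\om(n)$, so its ball contains a point $y'$ with $\delta(g_n\phi(y'))\ge\ep$. By \eqref{eq:Lipschitz},
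\[
g_n\phi(y)=\exp(\Ad(g_n)X)\,g_n\phi(y'),\qquad\|\Ad(g_n)X\|\le b^{\ell_n+1}\cdot2C_3r_0b^{-\ell_n}=2bC_3r_0.
\]
By \eqref{eq:Mahler} the points $g_n\phi(y)\Gamma$ with $\ell_n\ge q_0$ therefore form a bounded set. Only finitely many $n$ have $\ell_n<q_0$. Hence $y\in S$.
\end{proof}

\section{Bounded orbits of lacunary sequences and diagonalizable flows}\label{sec:flows}

In this section we verify the hypotheses of Proposition \ref{prop:main}, and prove Theorems \ref{thm:sequence} and \ref{thm:flow}. Let $G$ and $\Gamma$ be as in Section \ref{sec:short}. We consider two situations.
\begin{enumerate}[{\rm(I)}]
\item $H=G$, and $g$ ranges over $G$.
\item $D\in\fg$ is nonzero and $\ad D$ is diagonalizable over $\R$. The Lie algebra of $H$ is the sum of the eigenspaces of $\ad D$ with positive eigenvalues, and $g$ ranges over $\{\exp(tD):t\ge0\}$.
\end{enumerate}
The first part of the proof below is a standard argument (cf.~\cite{Shah}).

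\begin{lemma}\label{lem:expansion}
In both situations there is $\sigma_1>0$ with the following property. For every nonempty bounded open set $\cO\subset H$ and every $g_*\in G$ there is $c>0$ such that
\[
\sup_{u\in\cO}\|gug_*w\|\ge c\|g\|^{\sigma_1}\quad\textrm{for all }g\textrm{ and all }w\in\cW.
\]
\end{lemma}

\begin{proof}
The constants $c>0$ below do not depend on $g$ or on the vectors involved. Let $V'$ be a real or complex irreducible representation of $G$, and write $\|g\|_{V'}$ for the operator norm on it. We first show that
\begin{equation}\label{eq:irreducible}
\sup_{u\in\cO}\|gug_*v\|\ge c\|g\|_{V'}\|v\|\quad\forall v\in V'.
\end{equation}
We may take $g_*=1$. By analyticity, $\cO v$ and $Hv$ have the same linear span.

In situation (I) this span is $V'$ when $v\ne0$. So the continuous function $(A,v)\mapsto\sup_{u\in\cO}\|Auv\|$ is positive on the product of the unit spheres of $\operatorname{End}(V')$ and $V'$. Then \eqref{eq:irreducible} follows by compactness.

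In situation (II), let $\pi$ be the spectral projection of $V'$ onto the eigenspace of the largest eigenvalue of $D$. The space of $H$-fixed vectors is $D$-invariant. If it contains an eigenvector with eigenvalue $\chi$, then by irreducibility and the Poincar\'e--Birkhoff--Witt theorem all eigenvalues of $D$ on $V'$ are at most $\chi$. So $\pi$ is the identity on the $H$-fixed vectors. For $v\ne0$ the span of $Hv$ contains a nonzero $H$-fixed vector, by Engel's theorem. Hence $\sup_{u\in\cO}\|\pi(uv)\|\ge c\|v\|$ by compactness. Since $\|gv'\|\ge c\|g\|_{V'}\|\pi(v')\|$ for all $v'\in V'$, we again get \eqref{eq:irreducible}.

Next, if $\fg$ acts faithfully on a representation $V''$ of $G$, then there is $\sigma_0>0$ such that
\begin{equation}\label{eq:faithful}
\|g\|_{V''}\ge c\|g\|^{\sigma_0}\quad\forall g\in G.
\end{equation}
By the Cartan decomposition it is enough to check this on $\exp(\fa)$, where $\fa$ is a maximal split abelian subalgebra. The weights of $V''$ span $\fa^*$, and their sum with multiplicities is zero. So their maximum is positive on the unit sphere of $\fa$, and \eqref{eq:faithful} follows.

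In Case B the representation $V$ is irreducible, since it is spanned by $Gv_0$ and $\R v_0$ is a whole weight space of $\fa$. It is faithful, and $\inf_{w\in\cW}\|w\|>0$ by \eqref{eq:unique}. So the lemma follows from \eqref{eq:irreducible} and \eqref{eq:faithful}.

In Case A we write $V\otimes\C=\bigoplus_iV_i$, where the $V_i$ are irreducible and are defined over a number field, of degree $e$ say. Let $w=\sum_iw_i\in\cW$ with $w_i\in V_i$, and put $\Theta:=\sup_{u\in\cO}\|gug_*w\|$. By \eqref{eq:irreducible},
\begin{equation}\label{eq:components}
\Theta\ge c\|g\|_{V_i}\|w_i\|\quad\forall i.
\end{equation}
Since $g$ has determinant $1$ on each $V_i$, this gives $\Theta\ge c\|w\|$. In a fixed basis defined over the number field, the coordinates of $w_i$ are algebraic numbers with bounded denominators, and all their conjugates are $O(\|w\|)$. Taking the field norm of a nonzero coordinate, we find that
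\[
w_i\ne0\quad\Longrightarrow\quad\|w_i\|\ge c\|w\|^{1-e}.
\]
The annihilator in $\fg$ of the submodule generated by $w$ is a rational ideal. It is proper by \eqref{eq:not-fixed}, so it is zero. Therefore $\fg$ acts faithfully on $\bigoplus_{w_i\ne0}V_i$. There are only finitely many such sums, so \eqref{eq:faithful} holds for all of them with the same constants. Now \eqref{eq:components} gives $\Theta\ge c\|g\|^{\sigma_0}\|w\|^{1-e}$. Together with $\Theta\ge c\|w\|$ this yields $\Theta^e\ge c\|g\|^{\sigma_0}$.
\end{proof}

\begin{proposition}\label{prop:two-cases}
Let $\phi:\Omega\to Hg_*$ be an analytic submersion. Suppose either that we are in situation {\rm(I)} and $(g_n)$ is a lacunary family, or that we are in situation {\rm(II)} and $g_n=\exp(nD)$ for $n\in\N$. Then the set of $y$ for which $\{g_n\phi(y)\Gamma\}_n$ is bounded is HAW on $\Omega$.
\end{proposition}

\begin{proof}
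We check the hypotheses of Proposition \ref{prop:main}. In situation (I) write $g_n=k_n\exp(D_n)k_n'$, where $k_n,k_n'$ lie in a maximal compact subgroup and $D_n\in\fa$. Let $X$ be a root vector for a restricted root which is largest at $D_n$. Then (a) holds with $X_n$ the unit multiple of $\Ad(k_n')^{-1}X$.

In situation (II) let $\chi>0$ be the largest eigenvalue of $\ad D$. Then $\|g_n\|$ is comparable to $e^{\chi n}$, so the family is lacunary. A unit eigenvector of $\ad D$ for $\chi$ is nilpotent and lies in $\fh$, which gives (a).

Since $\phi$ is an open map to $Hg_*$, condition (b) holds with $\sigma=\min\{\sigma_1/2,1\}$ by Lemma \ref{lem:expansion} and \eqref{eq:lacunary}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sequence}]
We may assume that $G/\Gamma$ is not compact. The natural map $G/\Gamma\to\Ad G/\Ad\Gamma$ is a finite covering, so it does not affect boundedness. The space $G/\Gamma$ has an atlas whose charts are inverse to maps $y\mapsto\psi(y)\Gamma$, where $\psi$ is an analytic parametrization of a small open subset of $G$. Now apply Proposition \ref{prop:two-cases} in situation (I) to $\phi=\Ad\circ\,\psi$.
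\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
The orbits of the identity component of $G$ in $G/\Gamma$ are open and closed, and each is a quotient of that component by a lattice. So we may assume that $G$ is connected.

We use the standard structure theory of lattices (cf.~\cite[Section 6]{BQ} and \cite[Chapters V and VIII]{Raghunathan}). Let $R$ be the largest closed normal amenable subgroup of $G$. Then $G/R$ is semisimple with trivial centre and no compact factors, $\Gamma\cap R$ is cocompact in $R$, and the image $\Gamma'$ of $\Gamma$ is a lattice in $G/R$. In particular, the map $G/\Gamma\to(G/R)/\Gamma'$ is proper. Moreover, $G/R=G_1\times\cdots\times G_p$, and $\Gamma'$ has a subgroup of finite index of the form $\Gamma_1\times\cdots\times\Gamma_p$, where $\Gamma_i$ is an irreducible lattice in $G_i$. Let $\pi_i:G\to G_i$ be the projections. Then a set $A\subset G$ has bounded image in $G/\Gamma$ if and only if $\pi_i(A)$ has bounded image in $G_i/\Gamma_i$ for every $i$.

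Since $F$ is $\Ad$-diagonalizable, so is $\pi_i(F)$. By the real Jordan decomposition,
\[
\pi_i(g_t)=k_{i,t}\exp(tD_i),
\]
where $\{k_{i,t}\}_{t\in\R}$ is a relatively compact one-parameter group commuting with $\exp(tD_i)$, and $\ad D_i$ is diagonalizable over $\R$. So for $g\in G$ the orbit $Fg\Gamma$ is bounded if and only if for every $i$ the set
\begin{equation}\label{eq:factor}
\{\exp(nD_i)\pi_i(g)\Gamma_i:n\in\Z\}
\end{equation}
is bounded. The same holds for $F^+$, with $n\in\N$. This condition is automatic if $D_i=0$ or if $G_i/\Gamma_i$ is compact. Finite intersections of HAW sets are HAW, so it suffices to treat each of the remaining indices $i$ separately.

(i) Take a chart of $G/\Gamma$ given by an analytic parametrization $\psi:\Omega\to G$. The map $\pi_i\circ\psi$ is an analytic submersion to $G_i$, and the family $(\exp(nD_i))_{n\in\Z}$ is lacunary. By Proposition \ref{prop:two-cases} in situation (I), the set of $y$ for which \eqref{eq:factor} is bounded with $g=\psi(y)$ is HAW on $\Omega$.

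(ii) Write $x=g_*\Gamma$, and let $\psi:\Omega\to H^+$ be an analytic parametrization of an open subset of $H^+$. The differential of $\pi_i$ maps the Lie algebra of $H^+$ onto the sum of the eigenspaces of $\ad D_i$ with positive eigenvalues. Hence $\phi(y):=\pi_i(\psi(y)g_*)$ is an analytic submersion to $H\pi_i(g_*)$, where $H$ is the group of situation (II) for $D_i$. Proposition \ref{prop:two-cases} completes the proof.
\end{proof}

\section{Application to weighted badly approximable matrices}\label{sec:application}

In this section we prove Theorem \ref{thm:matrices}. Put
\[
D:=\operatorname{diag}(r_1,\ldots,r_m,-s_1,\ldots,-s_n),\qquad u(Y):=\begin{pmatrix}I_m&Y\\0&I_n\end{pmatrix},
\]
and let $U:=\{u(Y):Y\in\R^{m\times n}\}$. By the weighted Dani correspondence \cite[Theorem 2.5]{Kleinbock}, a matrix $Y$ belongs to $\Bad(\mathbf r,\mathbf s)$ if and only if $\{\exp(tD)u(Y)\Z^{m+n}:t\ge0\}$ is bounded in $\SL_{m+n}(\R)/\SL_{m+n}(\Z)$. For unequal weights $U$ is smaller than the expanding horospherical subgroup, so Theorem \ref{thm:flow} (ii) does not apply directly.

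We work in Case A with $G=\Ad\SL_{m+n}(\R)$ and $\fg_\Z=\mathfrak{sl}_{m+n}(\Z)$, and we use the same notation for a matrix and its image in $G$. The following lemma is of a known type (cf.~\cite{KW-08}). We include the short proof.

\begin{lemma}\label{lem:matrix-expansion}
There is $\chi>0$ such that for every ball $B\subset\R^{m\times n}$ there is $c>0$ with
\[
\max_{Y\in B}\|\exp(tD)u(Y)w\|\ge ce^{\chi t}\quad\forall t\ge0,\ \forall w\in\cW.
\]
\end{lemma}

\begin{proof}
Write $V=V^G\oplus V'$, where $V^G$ is the space of fixed vectors and $V'$ is its invariant complement. Both are defined over $\Q$. Let $\pi^+$ be the spectral projection of $V$ onto the sum of the eigenspaces of $D$ with positive eigenvalues, and let $\chi$ be the smallest positive eigenvalue.

We claim that $\pi^+$ is the identity on the space of $U$-fixed vectors in $V'$. This space is spanned by weight vectors for the diagonal matrices. Let $v$ be one of them. Denote the matrix units by $E_{ij}$, and put $D_{ij}:=E_{ii}-E_{m+j,m+j}$ for $1\le i\le m$ and $1\le j\le n$. Since $E_{i,m+j}\cdot v=0$, the representation theory of $\mathfrak{sl}_2$ shows that the eigenvalue of $D_{ij}$ on $v$ is nonnegative, and that it is zero only if $E_{m+j,i}\cdot v=0$. The matrices $E_{i,m+j}$ and $E_{m+j,i}$ generate $\fg$, and $v$ is not fixed by $G$. So at least one of these eigenvalues is positive. The claim follows from the identity $D=\sum_{i,j}r_is_jD_{ij}$.

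For $v\in V'\setminus\{0\}$ the span of $Uv$ contains a nonzero $U$-fixed vector. By the claim, the polynomial map $Y\mapsto\pi^+(u(Y)v)$ is not identically zero. Compactness then gives
\[
\max_{Y\in B}\|\pi^+(u(Y)v)\|\ge c\|v\|\quad\forall v\in V'.
\]
By \eqref{eq:not-fixed}, the component $w'\in V'$ of any $w\in\cW$ is a nonzero element of a fixed lattice in $V'$. So $\|w'\|$ is bounded away from zero. Since $\pi^+(u(Y)w)=\pi^+(u(Y)w')$ and $\|\exp(tD)v\|\ge ce^{\chi t}\|\pi^+(v)\|$ for $v\in V$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrices}]
We apply Proposition \ref{prop:main} with $H=U$, $\phi=u$ and the family $(\exp(tD))_{t\in\N}$. Choose $i$ and $j$ such that $r_i$ and $s_j$ are the largest entries of $\mathbf r$ and $\mathbf s$. Then $r_i+s_j$ is the largest eigenvalue of $\ad D$, so $\|\exp(tD)\|$ is comparable to $e^{(r_i+s_j)t}$. Hence the family is lacunary, and (a) holds with the unit multiple of $E_{i,m+j}$. Condition (b) follows from Lemma \ref{lem:matrix-expansion}.

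A trajectory is bounded for $t\ge0$ if and only if it is bounded for $t\in\N$. So $\Bad(\mathbf r,\mathbf s)$ is HAW. The statement on dimension follows because countable intersections of HAW sets are HAW.
\end{proof}

\section{Final remarks}\label{sec:final-remarks}\label{sec:final}

We close with three comments on the scope of Theorems \ref{thm:flow} and \ref{thm:sequence}.

(i) In the proof of Theorem \ref{thm:flow} (i), diagonalizability served only to show that each $\pi_i(F)$ is either relatively compact or lacunary at integer times. The second alternative holds whenever $\Ad\pi_i(g_1)$ has an eigenvalue off the unit circle, even if there are Jordan blocks. So the conclusion is valid for every flow each of whose factors is either relatively compact or has such an eigenvalue. It fails for the horocycle flow on $\SL_2(\R)/\SL_2(\Z)$, whose bounded orbits are periodic and form a set of dimension $2$.

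(ii) Condition \eqref{eq:lacunary} cannot be dropped from Theorem \ref{thm:sequence}. Let $(g_n)$ enumerate a lattice in the positive diagonal subgroup of $\SL_3(\R)$. Then the count in \eqref{eq:lacunary} is only $O(\log R)$. But the set of points in $\SL_3(\R)/\SL_3(\Z)$ with bounded orbit has Hausdorff dimension $2$, by Einsiedler, Katok and Lindenstrauss \cite{EKL}.

(iii) We used that $\phi$ parametrizes an open piece of a coset of a subgroup. This lets us take the direction $Z$ in Step 4 of Section \ref{sec:winning} nilpotent and independent of the point. For a general analytic submanifold the most expanded direction varies from point to point, and we have not treated this case.

\begin{thebibliography}{99}

\bibitem{An} J. An, \emph{2-dimensional badly approximable vectors and Schmidt's game}, Duke Math. J. 165 (2016), 267--284.

\bibitem{AGGL} J. An, A. Ghosh, L. Guan and T. Ly, \emph{Bounded orbits of diagonalizable flows on finite volume quotients of products of $\SL_2(\R)$}, Adv. Math. 354 (2019), 106743.

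\bibitem{AGK} J. An, L. Guan and D. Kleinbock, \emph{Bounded orbits of diagonalizable flows on $\SL_3(\R)/\SL_3(\Z)$}, Int. Math. Res. Not. IMRN (2015), no. 24, 13623--13652.

\bibitem{BPV} D. Badziahin, A. Pollington and S. Velani, \emph{On a problem in simultaneous Diophantine approximation: Schmidt's conjecture}, Ann. of Math. 174 (2011), 1837--1883.

\bibitem{BV} D. Badziahin and S. Velani, \emph{Multiplicatively badly approximable numbers and generalised Cantor sets}, Adv. Math. 228 (2011), 2766--2796.

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on finite volume homogeneous spaces}, Invent. Math. 187 (2012), 37--59.

\bibitem{Beresnevich} V. Beresnevich, \emph{Badly approximable points on manifolds}, Invent. Math. 202 (2015), 1199--1240.

\bibitem{BNY} V. Beresnevich, E. Nesharim and L. Yang, \emph{$\Bad(\mathbf w)$ is hyperplane absolute winning}, Geom. Funct. Anal. 31 (2021), 1--33.

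\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. Inst. Hautes \'Etudes Sci. 67 (1988), 5--42.

\bibitem{BFKRW} R. Broderick, L. Fishman, D. Kleinbock, A. Reich and B. Weiss, \emph{The set of badly approximable vectors is strongly $C^1$ incompressible}, Math. Proc. Cambridge Philos. Soc. 153 (2012), 319--339.

\bibitem{BFS} R. Broderick, L. Fishman and D. Simmons, \emph{Badly approximable systems of affine forms and incompressibility on fractals}, J. Number Theory 133 (2013), 2186--2205.

\bibitem{Cassels} J. W. S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, 1959.

\bibitem{Dani-85} S. G. Dani, \emph{Divergent trajectories of flows on homogeneous spaces and Diophantine approximation}, J. Reine Angew. Math. 359 (1985), 55--89.

\bibitem{Dani-86} S. G. Dani, \emph{Bounded orbits of flows on homogeneous spaces}, Comment. Math. Helv. 61 (1986), 636--660.

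\bibitem{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. 164 (2006), 513--560.

\bibitem{GR} H. Garland and M. S. Raghunathan, \emph{Fundamental domains for lattices in ($\R$-)rank 1 semisimple Lie groups}, Ann. of Math. 92 (1970), 279--326.

\bibitem{Guan-Wu} L. Guan and W. Wu, \emph{Bounded orbits of certain diagonalizable flows on $\SL_n(\R)/\SL_n(\Z)$}, Trans. Amer. Math. Soc. 370 (2018), 4661--4681.

\bibitem{Kleinbock} D. Kleinbock, \emph{Flows on homogeneous spaces and Diophantine properties of matrices}, Duke Math. J. 95 (1998), 107--124.

\bibitem{KLW} D. Kleinbock, E. Lindenstrauss and B. Weiss, \emph{On fractal measures and Diophantine approximation}, Selecta Math. 10 (2004), 479--523.

\bibitem{KM-96} D. Kleinbock and G. A. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996), 141--172.

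\bibitem{KM-98} D. Kleinbock and G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998), 339--360.

\bibitem{KW-08} D. Kleinbock and B. Weiss, \emph{Dirichlet's theorem on Diophantine approximation and homogeneous flows}, J. Mod. Dyn. 2 (2008), 43--62.

\bibitem{KW-10} D. Kleinbock and B. Weiss, \emph{Modified Schmidt games and Diophantine approximation with weights}, Adv. Math. 223 (2010), 1276--1298.

\bibitem{KW-13} D. Kleinbock and B. Weiss, \emph{Modified Schmidt games and a conjecture of Margulis}, J. Mod. Dyn. 7 (2013), 429--460.

\bibitem{KSW} D. Kong, B. Sun and Z. Wang, \emph{Open dynamical systems with a moving hole}, arXiv preprint, 2025.

\bibitem{LMMS} E. Lindenstrauss, G. A. Margulis, A. Mohammadi and N. A. Shah, \emph{Quantitative behavior of unipotent flows and an effective avoidance principle}, J. Anal. Math. 153 (2024), 1--61.

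\bibitem{Margulis} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Morris} D. W. Morris, \emph{Introduction to arithmetic groups}, Deductive Press, 2015.

\bibitem{NS} E. Nesharim and D. Simmons, \emph{$\Bad(s,t)$ is hyperplane absolute winning}, Acta Arith. 164 (2014), 145--152.

\bibitem{PS} Y. Peres and W. Schlag, \emph{Two Erd\H{o}s problems on lacunary sequences: chromatic number and Diophantine approximation}, Bull. Lond. Math. Soc. 42 (2010), 295--300.

\bibitem{Raghunathan} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Schmidt} W. M. Schmidt, \emph{Badly approximable systems of linear forms}, J. Number Theory 1 (1969), 139--154.

\bibitem{Shah} N. A. Shah, \emph{Limit distributions of expanding translates of certain orbits on homogeneous spaces}, Proc. Indian Acad. Sci. Math. Sci. 106 (1996), 105--125.

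\end{thebibliography}

\end{document}
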